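\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cpar}{\chi_{\parallel}}
\newcommand{\cper}{\chi_{\perp}}
\newcommand{\eps}{\epsilon}

\title{Wandering Domains and Attracting Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a holomorphic endomorphism of $\PP^k$ with an invariant line $L$.
Denote by $\cpar$ and $\cper$ the maximal growth rates of the derivative along
and across $L$, and by $\nu$ the product of the local degrees of $F|_L$ at its
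critical points.

We prove that if $\cper+9\nu^2\cpar<0$ then every Fatou component in the basin of
$L$ is preperiodic. Neither an invariant fibration nor any hyperbolicity of $F|_L$
is assumed. The condition holds for all superattracting lines, which settles a
problem posed by Dujardin. In particular, a regular polynomial endomorphism of
$\C^2$ has no wandering Fatou component in the basin of infinity.

We also show that attraction alone is not enough. For every $N$ we construct an
endomorphism of $\PP^2$ with an attracting line such that $\cper+N\cpar<0$,
$F|_L$ is subhyperbolic, and the basin of $L$ contains a wandering Fatou component.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}
By Sullivan's theorem \cite{Su}, every Fatou component of a rational map of the
sphere is preperiodic. This fails for endomorphisms of $\PP^2$, as Astorg, Buff,
Dujardin, Peters and Raissy discovered \cite{ABDPR}, and for H\'enon maps
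\cite{BB}. One may still expect the theorem to hold where the dynamics is
asymptotically one-dimensional. The simplest such region is the basin of an
attracting invariant line.

The question has been studied for polynomial skew products
$(z,w)\mapsto(p(z),q(z,w))$, near the fiber over an attracting fixed point of $p$.
Lilov \cite{Li} excluded wandering components when the fixed point is
superattracting, and Ji \cite{Ji1} when its multiplier is small enough. For an
arbitrary attracting multiplier they were excluded by Peters and Smit \cite{PS}
when the map of the fiber is subhyperbolic, by Ji \cite{Ji2} under assumptions of
non-uniform hyperbolicity, and by Ji and Shen \cite{JS} in the unicritical case.
All these proofs rely on the invariant fibration.

In his ICM survey \cite[Section 3]{Du}, Dujardin asks for large families of maps
without wandering domains, and for new mechanisms which produce such domains. As
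the first case beyond skew products he proposes the neighborhood of a
superattracting invariant line. This includes the basin of infinity of every
regular polynomial map of $\C^2$, whose dynamics was studied in \cite{BJ}. We
settle this case in every dimension and under a weaker hypothesis. We then show
that the expected statement is false for lines which are merely attracting.

\paragraph{Decomposition of orbits.}
Lilov's method compares the size of the images of a small disk with their distance
to the line. In a skew product the disk stays in fibers, and its size can be
estimated fiber by fiber. In general the disk tilts, and once it is smaller than
its distance to $L$, the dynamics of $L$ gives no direct control of it.

We use instead a decomposition resembling that of Graczyk and Smirnov \cite[Section 7]{GS}, who build on
Przytycki's shrinking neighborhoods \cite{P98}. They cut a backward orbit into
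blocks, replace the pull-back by a round disk at the end of each block, and record
the degree. The chains of disks in Section~2 draw on their construction.
In their work, summability along critical orbits pays for the losses.
Here the contraction towards $L$ pays for them. We carry along the orbit a disk
which is much wider than its distance to $L$ and need not lie in the Fatou set.
Each block multiplies the time by $2\nu$ and the degree by at most $\nu$. A map of
such small degree cannot contract any fixed subdisk too much, and this restores
Lilov's comparison.

\subsection{Main concepts and statements of results}

\paragraph{Exponents of an invariant line.}
Let $F$ be a holomorphic endomorphism of $\PP^k$, $k\ge2$, of degree $d\ge2$, and
let $L$ be a line with $F(L)=L$. Then $f:=F|_L$ is a rational map of degree $d$.
Let $D^\perp F$ be the map induced by $DF$ on the normal bundle of $L$. Put
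\[
\cpar:=\lim_{n\to\infty}\frac1n\log\sup_L|(f^n)'|,\qquad
\cper:=\lim_{n\to\infty}\frac1n\log\sup_L\|D^\perp F^n\| .
\]
The limits exist by subadditivity and do not depend on the metrics. We have
$\cpar>0$, since $f$ has repelling cycles.

\begin{defi}
The line $L$ is \emph{attracting} if $\cper<0$. It is \emph{superattracting} if
$D^\perp F\equiv0$, in which case $\cper=-\infty$. The \emph{basin} of $L$ is the
set of points whose orbits tend to $L$.
\end{defi}

Let $\ell(c)$ be the local degree of $f$ at a critical point $c$, and set
$\nu:=\prod_c\ell(c)$. Since $\sum_c(\ell(c)-1)=2d-2$, we have $2\le\nu\le4^{d-1}$.

\paragraph{Strongly attracting lines.}
We call a Fatou component of $F$ \emph{bulging} if it meets $L$.

\begin{theo}\label{main}
Suppose that
\[
\cper+9\nu^2\cpar<0 .
\]
Then every Fatou component of $F$ which meets the basin of $L$ is eventually mapped
to a bulging component, and it is preperiodic. In particular, this holds for every
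superattracting line.
\end{theo}

A polynomial map of $\C^2$ is \emph{regular} if it extends to an endomorphism of
$\PP^2$ of degree at least two. The line at infinity is then superattracting.

\begin{coro}
Every wandering Fatou component of a regular polynomial map of $\C^2$ consists of
points with bounded orbits in $\C^2$. If the map induced on the line at infinity
has empty Fatou set, then the basin of infinity lies in the Julia set.
\end{coro}

\paragraph{Wandering domains.}
The hypothesis of Theorem~\ref{main} cannot be relaxed to $\cper<0$, nor can the
coefficient $9\nu^2$ be replaced by an absolute constant.

\begin{theo}\label{example}
For every integer $N\ge0$ there is a regular polynomial map $F$ of $\C^2$, of degree
$8(N+2)^2+2$, with an invariant line $L$ such that
\begin{itemize}
\item $\cper+N\cpar<0$, so that $L$ is attracting,
\item one critical point of $f=F|_L$ is mapped to a repelling fixed point, and the
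others lie in the basin of a superattracting fixed point,
\item the basin of $L$ contains a wandering Fatou component of $F$.
\end{itemize}
\end{theo}

Thus the theorem of Peters and Smit depends on the fibration in an essential way.
We do not determine the best coefficient in Theorem~\ref{main}.

The example starts from the resonance with which Peters and Vivas \cite{PV}
produced wandering disks in isolated fibers of a skew product. The new ingredient
is a non-constant transverse derivative, which makes the special fibers attract
their neighbors. Trapping orbits by an attracting fixed point of a limiting return
map is an idea from \cite{ABDPR}. Chains of boxes which return through a fold after
longer and longer stays near a hyperbolic set appear in \cite{CV,BB}.

\paragraph{Notation and conventions.}
Choose homogeneous coordinates $x=[Z:W]$, with $Z\in\C^{k-1}$ and $W\in\C^2$, in
which $L=\{Z=0\}$. For $W\ne0$ put
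\[
\pi(x):=[0:W]\in L,\qquad |x|:=\|Z\|/\|W\| .
\]
Distances, derivatives and disks $B(y,r)$ on $L$ refer to the spherical metric
$|dw|/(1+|w|^2)$, except for explicit computations in coordinates. The symbol
$\lesssim$ denotes an inequality up to a constant factor. Attracting cycles include
the superattracting ones. We use the following classical results.

\begin{fact}[\cite{Su}, \cite{Mi}]\label{classical}
Every Fatou component of a rational map of degree at least two is eventually mapped
to a periodic one. The latter is an attracting basin, a parabolic basin, a Siegel
disk, or a Herman ring. There are finitely many attracting cycles. The Julia set is
the closure of the repelling cycles, and it is either the whole sphere or nowhere
dense.
\end{fact}

\part{Strongly attracting lines}

\section{Contraction of preimages}
This section concerns only the rational map $f$. Our goal is to bound the size of
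pull-backs without any assumption on the critical orbits.

\begin{prop}\label{pullback}
Let $X\subset L$ be a compact set which contains no attracting periodic point. For
every $\eps>0$ there is $C$ with the following property. If
$y,f(y),\dots,f^n(y)\in X$ and $r>0$, then the component of $f^{-n}(B(f^n(y),r))$
containing $y$ lies in $B(y,Ce^{\eps n}r^{1/\nu})$.
\end{prop}

For points of the Julia set, a bound of this form with some exponential rate and
some exponent is due to Denker, Przytycki and Urba\'nski \cite{DPU}. Subexponential
estimates of derivatives for unicritical polynomials were found by Levin, Przytycki
and Shen \cite{LPS}. As in these papers and in \cite{P93}, we use that a disk near
$X$ cannot be mapped compactly into itself. We include a proof because the
condition in Theorem~\ref{main} depends on the precise form of the bound.

\subsection{Constants and scales}
Fix $\eps\in(0,1)$. The construction depends on constants $A_0>1$ and
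$0<\delta<\beta<1$. Call $y$ \emph{near} if $\dist(y,c)<\beta$ for a critical point
$c$, and \emph{far} otherwise. Define
\[
\begin{array}{llll}
\text{far:}& g(y,r)=r|f'(y)|,& A(y)=e^{\eps},& \hat B(y,r)=B(y,r),\\[2pt]
\text{near:}& g(y,r)=r\max(r,\dist(y,c))^{\ell(c)-1},& A(y)=A_0,& \hat B(y,r)=B(y,4r).
\end{array}
\]
Note that $g(y,r)/r$ is non-decreasing in $r$. We choose $A_0,\beta,\delta$, in this
order, so that the following conditions hold for all $r\le\delta$.
\begin{itemize}
\item[(i)] $|f'|\le e^{-\eps/2}A(y)g(y,r)/r$ on $\hat B(y,r)$, and
$f(\hat B(y,r))\subset B(f(y),A(y)g(y,r))$.
\item[(ii)] The component of $f^{-1}\big(B(f(y),g(y,r)/A(y))\big)$ containing $y$
lies in $B(y,r)$.
\item[(iii)] If $y,\dots,f^{n-1}(y)\in X$ then
$\prod_{j<n}A(f^j(y))\lesssim e^{2\eps n}$.
\item[(iv)] Critical points are more than $10\beta$ apart, and attracting periodic
points are at distance more than $10\delta$ from $X$.
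\end{itemize}

To see that this is possible, write $f$ near a critical point as $u\mapsto u^\ell$
in conformal coordinates. The derivative of this map on $B(u,4r)$ is
$\lesssim\max(r,|u|)^{\ell-1}$. The component of the preimage of $B(u^\ell,s)$
containing $u$ has diameter $\lesssim\min(s^{1/\ell},s|u|^{1-\ell})$. Hence (i) and
(ii) hold at near points with $A_0$ depending only on $f$.

A periodic critical point does not belong to $X$. For a non-periodic critical point
$c$, the minimal return time to $B(c,\beta)$ tends to infinity as $\beta\to0$. This
gives (iii) for small $\beta$. Finally, (i) and (ii) hold at far points once
$\delta$ is small enough.

\subsection{Chains of disks}

\begin{defi}
A \emph{chain} is a sequence $(y_j,r_j)$, $0\le j\le m$, with $y_j\in X$ and
$0<r_j\le\delta$, such that for every $j<m$ we have $r_{j+1}\ge A(y_j)g(y_j,r_j)$ and
one of the following holds:
\begin{itemize}
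\item $y_{j+1}=f(y_j)$,
\item $y_{j+1}$ and $f(y_j)$ are both at distance at most $r_{j+1}$ from the same
critical point.
\end{itemize}
\end{defi}

Write $\hat B_j:=\hat B(y_j,r_j)$. By (i), in both cases
\begin{equation}\label{inclusion}
f(\hat B_j)\subset B(f(y_j),r_{j+1})\subset\hat B_{j+1}.
\end{equation}

\begin{lem}\label{large}
There is $u>0$ such that every chain with $r_0=\delta$ has $r_m\ge u$.
\end{lem}
\begin{proof}
By (i) and \eqref{inclusion}, for $j\le m$ we have
\[
|(f^j)'|\le e^{-\eps j/2}r_j/r_0\le e^{-\eps j/2}\quad\text{on }B(y_0,\delta),
\qquad \dist(f^j(y_0),X)\le4\delta .
\]
Suppose that there are arbitrarily long such chains. Then a limit point $y$ of their
initial centers has these properties for all $j$. The disk $B(y,\delta)$ lies in the
Fatou set and its images shrink exponentially. This cannot happen in a parabolic
basin or in a rotation domain. By Fact~\ref{classical}, $y$ tends to an attracting
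cycle, contrary to (iv).

Hence $m$ is bounded. Since $r_{j+1}\gtrsim r_j^{d}$, the lemma follows.
\end{proof}

\begin{lem}\label{chain}
Every chain satisfies $r_m\ge u\,r_0^{\nu}$.
\end{lem}
\begin{proof}
Fix a chain. Consider all chains which use only its centers, are not longer, and
have initial radius at least as large. There are finitely many sequences of centers,
and for each of them the admissible radii form a compact set. Choose a chain which
minimizes $r_m/r_0^\nu$. Among the minimizers take $m$ minimal, and then $r_0$
maximal. It suffices to prove the inequality for this chain.

Call an index $j<m$ \emph{critical for $c$} if $\dist(y_j,c)\le r_j$. We claim that
each $c$ has at most one critical index. Suppose that $i<j$ are two of them. By the
definition of a chain and (iv), $\dist(f(y_{j-1}),c)\le r_j$. So \eqref{inclusion}
gives
\[
f^{j-i}(B(c,3r_i))\subset f^{j-i}(\hat B_i)\subset B(c,2r_j).
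\]
If $r_j\le r_i$, the Schwarz lemma yields an attracting periodic point within
$3\delta$ of $X$, which is impossible. Hence $r_j>r_i$.

Now delete the terms with indices $i,\dots,j-1$. If $i=0$, we get a chain with a
larger initial radius. If $i>0$, then $f(y_{i-1})$ and $y_j$ are both within $r_j$
of $c$, and $r_j>r_i\ge A(y_{i-1})g(y_{i-1},r_{i-1})$, so we again get a chain. In
both cases it is shorter and the ratio $r_m/r_0^\nu$ has not increased. This
contradiction proves the claim.

Let $\nu_j$ be the product of the local degrees $\ell(c)$ over the critical indices
smaller than $j$. By the claim, $\nu_j\le\nu$. For $t\ge1$ close to $1$, the quantity
$g(y_j,tr_j)$ equals $t^{\ell(c)}g(y_j,r_j)$ if $j$ is critical for $c$, and
$t\,g(y_j,r_j)$ if $j$ is not critical.

If all $r_j$ were smaller than $\delta$, then $(y_j,t^{\nu_j}r_j)$ would therefore be
a chain for some $t>1$. Its initial radius is larger, and its ratio is multiplied by
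$t^{\nu_m-\nu}\le1$. This contradicts our choice. So $r_j=\delta$ for some $j$, and
Lemma~\ref{large} gives $r_m\ge u\ge u\,r_0^\nu$.
\end{proof}

\paragraph{Proof of Proposition~\ref{pullback}.}
Put $y_j=f^j(y)$. For $s\le\delta$ define
\[
R_0=s,\qquad R_{j+1}=\min\big(\delta,\ g(y_j,R_j)/A(y_j)\big).
\]
By (ii), the pull-back of $B(y_n,R_n)$ along the orbit lies in $B(y,s)$. Let $i\le n$
be the last index with $R_i=\delta$, or $i=0$ if there is none. Then $R_i\ge s$. For
$i\le j\le n$ set $r_j=R_j\prod_{l=j}^{n-1}A(y_l)^{-2}$. These radii form a chain,
because for $i\le j<n$
\[
A(y_j)g(y_j,r_j)\le A(y_j)g(y_j,R_j)\frac{r_j}{R_j}
=A(y_j)^2R_{j+1}\frac{r_j}{R_j}=r_{j+1}.
\]
By Lemma~\ref{chain} and (iii),
$R_n=r_n\ge u\,r_i^\nu\ge c_0\,(s\,e^{-4\eps n})^\nu$ with a constant $c_0>0$.

Given $r$, take $s=(r/c_0)^{1/\nu}e^{4\eps n}$. If $s\le\delta$, we obtain the
required inclusion with $4\eps$ in place of $\eps$. If $s>\delta$, the inclusion is
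trivial after enlarging $C$, since the sphere is bounded. \hfill$\Box$

\section{Horizontal disks}
In this section and the next we assume the hypothesis of Theorem~\ref{main}. The
Main Lemma describes how a disk which is wide, compared with its distance to $L$,
passes through one block of the orbit.

\subsection{Blocks}
Choose $\chi>\cpar$ so that $\kappa:=9\nu^2\chi<-\cper$. Put
\[
K:=2\nu,\qquad \rho_n:=e^{-4\nu\chi n}.
\]
A \emph{block} starts at a time $n$ and ends at the time $Kn$. Its length is
$T=(K-1)n$.

Near $L$ we have $|F^j(x)|\lesssim e^{-\kappa'j}|x|$ for some $\kappa'>\kappa$. Also,
\begin{equation}\label{onestep}
\dist(\pi F(x),f(\pi x))\lesssim|x| .
\end{equation}
Since $|(f^j)'|\lesssim e^{\chi j}$, summing these errors gives
$\dist(\pi F^T(x),f^T(\pi x))\lesssim e^{\chi T}|x|$. Observe that
$\rho_{Kn}=e^{-8\nu^2\chi n}$ and
\[
e^{\chi T-\kappa n}=e^{-(\nu-1)^2\chi n}\rho_{Kn}.
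\]
Consequently, if $n$ is large and $|x|\le e^{-\kappa n}$, then
\begin{equation}\label{block}
|F^T(x)|\le e^{-\kappa Kn},\qquad
\dist(\pi F^T(x),f^T(\pi x))\le\rho_{Kn}/10 .
\end{equation}

Fix an open neighborhood $V\subset L$ of the attracting periodic points of $f$, with
$f(\overline V)\subset V$ and $\overline V$ contained in the Fatou set of $f$. If
there are no such points, take $V=\emptyset$. Put $X:=L\setminus V$.

\begin{defi}
Let $B\subset L$ be a round disk and $G$ a subdomain of the unit disk $\D$. A
holomorphic map $\psi:G\to\PP^k$ is a \emph{horizontal disk of order $n$ over $B$} if
$|\psi|\le e^{-\kappa n}$ on $G$ and $\pi\psi:G\to B$ is proper. Its \emph{degree} is
the degree of $\pi\psi$.
\end{defi}

\begin{lem}[Main Lemma]\label{mainlemma}
The following holds for all large $n$. Let $\psi:G\to\PP^k$ be a horizontal disk of
order $n$ and degree $D$ over $B(y,r)$, where $r\ge\rho_n^{3/2}$, and let
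$\pi\psi(t_0)=y$. Suppose that $y,f(y),\dots,f^T(y)\in X$ and that
$\dist(y',f^T(y))\le\rho_{Kn}/10$.

Then there is a domain $G'$ with $t_0\in G'\subset G$ on which $F^T\psi$ is a
horizontal disk of order $Kn$ over $B(y',\rho_{Kn})$, of degree at most $\nu D$.
\end{lem}
\begin{proof}
Write $\rho'=\rho_{Kn}=\rho_n^{2\nu}$. For $0\le j\le T$ let $W_j$ be the component of
$f^{-(T-j)}(B(f^T(y),2\rho'))$ containing $f^j(y)$. Apply Proposition~\ref{pullback}
with $\eps=\chi/2$, so that $e^{\eps T}\le\rho_n^{-1/4}$. For large $n$ we obtain
\[
W_j\subset B(f^j(y),2C\rho_n^{7/4})\subset B(f^j(y),\rho_n^{3/2}).
\]

Each critical point $c$ belongs to at most one $W_j$. Indeed, suppose that
$c\in W_i\cap W_j$ with $i<j$. Then $\dist(f^{j-i}(c),c)\le2\rho_n^{3/2}$. The set
$f(B(c,\rho_n))$ has diameter $\lesssim\rho_n^2$, and $e^{\chi T}\le\rho_n^{-1/2}$.
Hence $f^{j-i}$ maps $B(c,\rho_n)$ into a concentric disk of radius
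$O(\rho_n^{3/2})$. This gives an attracting periodic point within $O(\rho_n^{3/2})$
of $X$, which is impossible for large $n$.

Each $W_j$ is small, so it contains at most one critical point. By the
Riemann--Hurwitz formula and backward induction, $W_j$ is simply connected, and
$f:W_j\to W_{j+1}$ has degree $\ell(c)$ if $W_j$ contains a critical point $c$ and
degree $1$ otherwise. Therefore $f^T:W_0\to W_T$ has degree at most $\nu$.

Let $H$ be the component of $(\pi\psi)^{-1}(W_0)$ containing $t_0$. Since
$W_0\subset B(y,r)$, the map
\[
h:=f^T\pi\psi:H\to B(f^T(y),2\rho')
\]
is proper, of degree at most $\nu D$. By \eqref{block}, the map
$\tilde h:=\pi F^T\psi$ is within $\rho'/10$ of $h$.

Let $G'$ be the component of $\{t\in H:\tilde h(t)\in B(y',\rho')\}$ containing
$t_0$. On $G'$ the map $h$ takes values in $B(f^T(y),6\rho'/5)$, so $G'$ is relatively
compact in $H$. Hence $\tilde h:G'\to B(y',\rho')$ is proper. Near the boundary of
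$H$ we have $\dist(h,y')>3\rho'/2$. By Rouch\'e's theorem, $h$ and $\tilde h$ take the
value $y'$ equally often in $H$, which bounds the degree. The order is $Kn$ by
\eqref{block}.
\end{proof}

\subsection{Maps of small degree}
The next lemma is a standard estimate of Cartan type.

\begin{lem}\label{cartan}
Let $G\subset\D$ be a domain containing $0$, and let $\phi:G\to\D$ be a proper
holomorphic map of degree $D$ with $\phi(0)=0$. For $0<\alpha<1$, the component of
$\{|\phi|<(\alpha/16)^D\}$ containing $0$ lies in $\{|t|<\alpha\}$.
\end{lem}
\begin{proof}
Let $t_1,\dots,t_D$ be the zeros of $\phi$, and let $b$ be the Blaschke product of
$\D$ with these zeros. The maximum principle for $b/\phi$ shows that on $G$
\[
|\phi(t)|\ge|b(t)|\ge2^{-D}\prod_j\big||t|-|t_j|\big| .
\]
By Chebyshev's theorem, a monic real polynomial of degree $D$ has modulus at least
$(\alpha/8)^D$ at some point $s\in[\alpha/2,\alpha]$. Apply this to
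$\prod_j(s-|t_j|)$. The component in question cannot meet the circle $|t|=s$.
\end{proof}

\section{Fatou components}
\subsection{Bulging}
For skew products the next lemma is known, see \cite{Li,PS}. The proof does not
need a fibration.

\begin{lem}\label{bulge}
Let $y$ belong to the Fatou set of $f$. Then $y$ belongs to the Fatou set of $F$.
Moreover, for all large $j$, every point $x$ with $\pi x=f^j(y)$ and $|x|\le j^{-4}$
lies in a bulging component.
\end{lem}
\begin{proof}
The Fatou set of $F$ is completely invariant and is shared by all iterates of $F$.
We pass to an iterate and treat each residue class of $j$ separately. By
Fact~\ref{classical}, we may thus assume that $y$ lies in a fixed component of $f$
and that $|F(x)|\le|x|/2$ near $L$.

In an attracting basin, take a small disk $U$ around the fixed point with
$f(\overline U)\subset U$. By \eqref{onestep}, the set $\{\pi x\in U,\ |x|<\eta\}$ is
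forward invariant for small $\eta$.

In a rotation domain, let $u$ be the linearizing coordinate. While $\pi x$ stays in a
given compact part of the domain, one step of $F$ changes $|u(\pi x)|$ by $O(|x|)$.
These errors are summable, so the orbits of all points close to $y$ project into a
compact part of the domain.

In both cases Montel's theorem gives the first claim. The orbit of $y$ has compact
closure in the Fatou set of $f$. Hence every point close enough to this closure lies
in a bulging component, which gives the second claim.

In a parabolic basin, the orbit of $y$ enters an attracting petal. Let $w$ be a local
coordinate at the fixed point. The petal has a coordinate
$\zeta=\mathrm{const}\cdot w^{-p}$, $p\ge1$, in which $f$ is
$\zeta\mapsto\zeta+1+o(1)$. For large $R$ consider
\[
\mathcal P=\{x:\ \operatorname{Re}\zeta(\pi x)>R,\ \ |x|<|\zeta(\pi x)|^{-3}\}.
\]
Moving $w$ by $O(|\zeta|^{-3})$ moves $\zeta$ by $O(|\zeta|^{-1})$. So on $\mathcal P$
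the map $F$ increases $\zeta\circ\pi$ by $1$, with an error of at most $1/2$, and it at
least halves $|x|$. Hence $F(\mathcal P)\subset\mathcal P$.

The set $\mathcal P$ is open, connected, and bounded in an affine chart, and it meets
$L$. It therefore lies in a bulging component. Since $\zeta(f^j(y))/j\to1$, both
claims follow.
\end{proof}

\begin{coro}\label{preperiodic}
Every bulging component is preperiodic.
\end{coro}
\begin{proof}
It contains a point $y$ of the Fatou set of $f$. By Fact~\ref{classical}, $f^i(y)$ and
$f^j(y)$ lie in the same Fatou component of $f$ for some $i<j$. By Lemma~\ref{bulge},
they lie in the same Fatou component of $F$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $\Omega$ be a Fatou component containing a point $x$ of the basin of $L$. Its
images $\Omega_n:=F^n(\Omega)$ are Fatou components. By Corollary~\ref{preperiodic},
it suffices to show that one of them is bulging. Suppose that none is.

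Then for all large $n$,
\begin{equation}\label{inX}
\xi\in\Omega_n,\ \ |\xi|\le e^{-\kappa n}\quad\Longrightarrow\quad
f^j(\pi\xi)\in X\ \text{ for }0\le j\le(K-1)n .
\end{equation}
Indeed, otherwise $f^T(\pi\xi)\in V$, and by \eqref{block} the point $F^T(\xi)$ is very
close to $\overline V$. By Lemma~\ref{bulge}, $\overline V$ is a compact subset of the
Fatou set of $F$, so $F^T(\xi)$ would lie in a bulging component.

\paragraph{Following the orbit of $x$.}
Put $x_n=F^n(x)$ and $y_n=\pi x_n$. Fix a large $n_0$ with
$|x_{n_0}|\le e^{-\kappa n_0}$, and set $n_i=K^in_0$. After a unitary change of the
coordinates $W$, we can write $x_{n_0}=[Z_0:1:0]$. Define
\[
\psi_0(t)=[Z_0:1:t\tan\rho_{n_0}],\qquad \psi_i=F^{n_i-n_0}\psi_0,\qquad t\in\D .
\]
The map $\psi_0$ is a horizontal disk of order $n_0$ and degree $1$ over
$B(y_{n_0},\rho_{n_0})$.

Apply the Main Lemma repeatedly, with $t_0=0$, $y=y_{n_i}$ and $y'=y_{n_{i+1}}$. Its
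hypotheses hold by \eqref{block} and \eqref{inX}. We obtain domains $G_i\ni0$ on which
$\psi_i$ is a horizontal disk of order $n_i$ over $B(y_{n_i},\rho_{n_i})$, of degree at
most $\nu^i$.

\paragraph{Passing to the Fatou set.}
Choose $\alpha\in(0,1)$ with $\psi_0(\{|t|\le\alpha\})\subset\Omega_{n_0}$. By
Lemma~\ref{cartan}, the restriction of $\psi_i$ to a subdomain of $\{|t|<\alpha\}$ is a
horizontal disk over the disk with center $y_{n_i}$ and radius
$(\alpha/16)^{\nu^i}\rho_{n_i}$. Since
\[
\nu^i=2^{-i}n_i/n_0=o(n_i),
\]
this radius exceeds $2\rho_{n_i}^{3/2}$ for large $i$. Fix such an index $I$, and put
$B^*=B(y_{n_I},\rho_{n_I}^{3/2})$.

\paragraph{Following an orbit of $f$.}
Let $y^*$ be any point of $B^*$. The restriction of $\psi_I$ to a subdomain of
$\{|t|<\alpha\}$ is a horizontal disk of order $n_I$ over $B(y^*,\rho_{n_I}^{3/2})$, and
it lies in $\Omega_{n_I}$.

Apply the Main Lemma repeatedly again, now with $y'=f^T(y)$. At each step take for
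$t_0$ any preimage of the current center. Since the disks now lie in the components
$\Omega_{n_i}$, condition \eqref{inX} applies to $\psi_i(t_0)$. Thus for every $i\ge I$
there is $t_i$ with $|t_i|<\alpha$ and
\begin{equation}\label{hit}
\psi_i(t_i)\in\Omega_{n_i},\qquad \pi\psi_i(t_i)=f^{n_i-n_I}(y^*),\qquad
|\psi_i(t_i)|\le e^{-\kappa n_i}.
\end{equation}

If the Fatou set of $f$ is not empty, it is dense, and we choose $y^*$ in it. By
\eqref{hit} and Lemma~\ref{bulge}, $\Omega_{n_i}$ is bulging for large $i$, a
contradiction.

If the Fatou set of $f$ is empty, apply \eqref{hit} to two points of $B^*$ which belong
to different cycles. By normality, a subsequence of $(\psi_i)$ converges uniformly on
$\{|t|\le\alpha\}$ to a map $\psi_\infty$ with values in $L$. Its image meets both
cycles, so $\psi_\infty$ is not constant. Each $f^j\psi_\infty$ is a limit of maps
$F^n\psi_0$, so the maps $f^j\psi_\infty$ form a normal family on $\{|t|<\alpha\}$.
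Hence the iterates of $f$ are normal on a non-empty open set, again a contradiction.
\hfill$\Box$

\part{Wandering domains}

\section{A resonant family}
Fix $N\ge0$ and put
\[
s=N+1,\qquad p=s+1,\qquad m=4p^2,\qquad d=2m+2 .
\]
For a large real number $\mu$ and a polynomial $P$ of degree less than $m$, define
\[
q(w)=w(w+1)(w-1)^{2m},\qquad f=\mu q,\qquad a(w)=1+w(w-1)^mP(w),
\]
and, with $\lambda=\mu^{-s}$,
\[
F(z,w)=\big(\lambda z\,a(w)+z^d,\ f(w)+z\big).
\]
The part of $F$ of top degree is $(z^d,\mu w^d)$, so $F$ is regular. The line
$L=\{z=0\}$ is invariant. The origin is a saddle with eigenvalues $\mu$ and $\lambda$,
and $F(0,1)=(0,0)$.

\begin{prop}\label{boxes}
For all large $\mu$ one can choose $P$, with coefficients bounded as $\mu\to\infty$, so
that the following holds. There are open bidisks $V_n$ which shrink to the point
$(0,1)$ and satisfy
\[
F^{n+1}(V_n)\subset V_{pn+s}
\]
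for all large $n$. The sets $F^j(V_n)$, $0\le j\le n$, lie in a bounded subset of
$\C^2$ which does not depend on $n$.
\end{prop}

\subsection{The limiting return map}
Let $\Phi(t)=\lim_n f^n(t\mu^{-n})$ be the Poincar\'e function of $f$ at $0$. It is
entire, $\Phi(t)=t+O(t^2)$, and $\Phi(\mu t)=f(\Phi(t))$. Since $a(0)=1$, the product
\[
\Psi(t):=\prod_{j\ge1}a\big(\Phi(t\mu^{-j})\big)
\]
is entire too. We will see that returns to the point $(0,1)$ are governed by the map
$t\mapsto t\Psi(t)$. For a skew product $a$ would be constant, and this map would be
the identity.

\begin{lem}\label{choice}
For all large $\mu$ there are $P$ and $t_0\neq0$, with the coefficients of $P$ bounded
as $\mu\to\infty$, such that
\[
\Phi(t_0)=1,\qquad t\Psi(t)=t_0+O\big((t-t_0)^m\big)\quad\text{as }t\to t_0 .
\]
\end{lem}
\begin{proof}
For $|w|\le1$ we have $f(w)=\mu w(1+O(w))$ uniformly in $\mu$. It follows that, for
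$|t|\le2$ and $P$ in a bounded set,
\[
\Phi(t)=t+O(1/\mu),\qquad \Psi(t)=1+O(1/\mu).
\]
Since $-1$ is a simple zero of $q$, there is $t_1=-1+O(1/\mu)$ with
$q(\Phi(t_1))=1/\mu$. Put $t_0=\mu t_1$. Then $\Phi(t_0)=f(\Phi(t_1))=1$.

We have $\Psi(\mu\tau)=a(\Phi(\tau))\Psi(\tau)$. So the second condition says that the
first $m$ Taylor coefficients at $\tau=t_1$ of
\[
\tau\,a(\Phi(\tau))\,\Psi(\tau)-t_1
\]
vanish. These coefficients define a holomorphic map of $P\in\C^m$ into $\C^m$. As
$\mu\to\infty$, it converges locally uniformly to the map which assigns to $P$ the
first $m$ Taylor coefficients at $\tau=-1$ of
\[
\tau+1+\tau^2(\tau-1)^mP(\tau).
\]
The limit is an affine isomorphism, because $\tau^2(\tau-1)^m$ does not vanish at $-1$.
Hence for large $\mu$ the original map has a zero close to the zero of the limit.
\end{proof}

\subsection{Passage near the saddle}
Fix $\mu$, $P$ and $t_0$ as in Lemma~\ref{choice}. The implicit constants in this
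subsection may depend on them, but not on $n$. Put $b=1/(\mu-\lambda)$ and
$\eps=\mu^{-n}$.

\begin{lem}\label{saddle}
Let $z_0,w_0=O(\eps)$, and put $(z_j,w_j)=F^j(z_0,w_0)$ and $t=\mu^n(w_0+bz_0)$. For
large $n$ the points $(z_j,w_j)$, $0\le j\le n$, are uniformly bounded, and
\[
w_n=\Phi(t)+O(\eps),\qquad z_n=\lambda^nz_0\big(\Psi(t)+O(\eps)\big).
\]
\end{lem}
\begin{proof}
Use the coordinate $v=w+bz$. Since $1-b\mu+b\lambda=0$, on bounded sets we have
\begin{equation}\label{local}
z_{j+1}=\lambda z_j\big(a(v_j)+O(|z_j|)\big),\qquad
v_{j+1}=f(v_j)+O\big(|z_j|(|v_j|+|z_j|)\big).
\end{equation}
Compare $v_j$ with the orbit $Y_j=\Phi(t\mu^{j-n})=O(\mu^{j-n})$ of $f$. Put
$e_j=|v_j-Y_j|$. Then $e_0=O(\eps^2)$.

Let $j<n$, and assume that $e_l\le\mu^{l-n}$ and $|z_l|\le\eps^{1/2}$ for all $l\le j$.
Then $v_l=O(\mu^{l-n})$, and the first equation in \eqref{local} gives
\[
|z_{l+1}|\le\lambda|z_l|\big(1+O(\mu^{l-n}+\eps^{1/2})\big).
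\]
The product of the last factors over $l<n$ is bounded. Hence $z_l=O(\lambda^l\eps)$ for
$l\le j+1$. Since $\lambda\mu\le1$, the second equation in \eqref{local} gives
\[
e_{l+1}\le\mu\big(1+O(\mu^{l-n})\big)e_l+O(\eps^2).
\]
Hence $e_l=O(\mu^l\eps^2)$ for $l\le j+1$. The constants do not depend on $j$, so for
large $n$ the assumption holds at $j+1$. By induction,
\[
z_l=O(\lambda^l\eps),\qquad e_l=O(\mu^l\eps^2),\qquad 0\le l\le n .
\]

This proves the boundedness and the formula for $w_n$. It also shows that
$\sum_{l<n}(e_l+|z_l|)=O(\eps)$. As $\sum_{l<n}|a(Y_l)-1|$ is bounded, we get
\[
\frac{z_n}{\lambda^n}=z_0\prod_{l<n}\big(a(Y_l)+O(e_l+|z_l|)\big)
=z_0\Big(\prod_{l<n}a(Y_l)+O(\eps)\Big).
\]
The last product consists of the first $n$ factors of $\Psi(t)$, and it differs from
$\Psi(t)$ by $O(\eps)$.
\end{proof}

\paragraph{Proof of Proposition~\ref{boxes}.}
Put $\sigma=1+b\lambda>0$ and
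\[
V_n=\big\{(z,w):\ |\sigma\mu^nz-t_0|<\eps^{1/(2p)},\ \ |w-1|<\eps^{1/m}\big\},
\qquad \eps=\mu^{-n}.
\]
Let $(z,w)\in V_n$ and $\tau=\sigma\mu^nz$. Then $z=O(\eps)$, $a(w)=1+O(\eps)$ and
$f(w)=O(\eps^2)$. Hence $(z_0,w_0):=F(z,w)$ satisfies
\[
z_0=\lambda z(1+O(\eps)),\qquad w_0=z+O(\eps^2),\qquad
\mu^n(w_0+bz_0)=\tau+O(\eps).
\]
By Lemma~\ref{saddle}, the next $n$ iterates are uniformly bounded, and
$(z',w'):=F^{n+1}(z,w)$ satisfies
\[
w'=\Phi(\tau)+O(\eps),\qquad z'=\lambda^{n+1}z\big(\Psi(\tau)+O(\eps)\big).
\]

Let $n'=pn+s$. The resonance $\lambda=\mu^{-s}$ gives $\mu^{n'}\lambda^{n+1}=\mu^n$. By
Lemma~\ref{choice}, and since $m\ge2p$,
\[
\sigma\mu^{n'}z'=\tau\Psi(\tau)+O(\eps)=t_0+O(\eps),\qquad
w'=1+O\big(\eps^{1/(2p)}\big).
\]
On the other hand, $\mu^{-n'}=\lambda\eps^p$. So the two bounds which define $V_{n'}$ are
constant multiples of $\eps^{1/2}$ and $\eps^{1/(4p)}$, respectively. For large $n$ we
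conclude that $(z',w')\in V_{n'}$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{example}}
Take $F$ from Proposition~\ref{boxes}. Its degree is $d=8(N+2)^2+2$.

\paragraph{Dynamics on the line.}
The critical point $1$ is mapped to the repelling fixed point $0$. The other finite
critical points of $f$ do not depend on $\mu$ and are not zeros of $q$. For large $\mu$
their images lie in $\{|w|\ge2\}$, where $|f(w)|\ge2|w|$. So they are attracted to
$\infty$.

\paragraph{Exponents.}
The spherical derivative of $f=\mu q$ is at most $\mu$ times that of $q$. Hence
$\cpar\le\log\mu+O(1)$ as $\mu\to\infty$. In the Fubini--Study metric,
\[
\|D^\perp F(0,w)\|=\lambda\,|a(w)|\left(\frac{1+|w|^2}{1+|f(w)|^2}\right)^{1/2}.
\]
The coefficients of $a$ are bounded and $\deg a\le d-2$, while $|f(w)|\gtrsim|w|^d$ for
$|w|\ge2$. So this norm is $O(\lambda)$, uniformly in $w$ and $\mu$. Therefore
$\cper\le-s\log\mu+O(1)$, and
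\[
\cper+N\cpar\le-\log\mu+O(1)<0
\]
for large $\mu$. Fix such a $\mu$.

\paragraph{The wandering component.}
Fix a large $n$. By Proposition~\ref{boxes}, the iterates of $F$ are uniformly bounded on
$V_n$, so $V_n$ lies in a Fatou component $\Omega$. Moreover, there are times
$T_j\to\infty$ such that $F^{T_j}\to(0,1)$ on $V_n$. By normality and the identity
theorem, $F^{T_j}\to(0,1)$ on all of $\Omega$. Since $L$ is attracting, $\Omega$ lies in
its basin.

Suppose that $F^{i+l}(\Omega)=F^i(\Omega)$ for some $i\ge0$ and $l\ge1$. Choose
$\xi,\xi'\in\Omega$ with $F^i(\xi')=F^{i+l}(\xi)$. Then
$F^{T_j}(\xi')=F^l(F^{T_j}(\xi))$ for large $j$. Passing to the limit gives
\[
(0,1)=F^l(0,1)=(0,0),
\]
which is false. Hence $\Omega$ is wandering. \hfill$\Box$

\begin{thebibliography}{99}
\bibitem{ABDPR} M.~Astorg, X.~Buff, R.~Dujardin, H.~Peters, J.~Raissy,
A two-dimensional polynomial mapping with a wandering Fatou component,
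\emph{Ann. of Math.} 184 (2016).
\bibitem{BJ} E.~Bedford, M.~Jonsson, Dynamics of regular polynomial endomorphisms of
$\C^k$, \emph{Amer. J. Math.} 122 (2000).
\bibitem{BB} P.~Berger, S.~Biebler, Emergence of wandering stable components,
\emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{CV} E.~Colli, E.~Vargas, Non-trivial wandering domains and homoclinic
bifurcations, \emph{Ergodic Theory Dynam. Systems} 21 (2001).
\bibitem{DPU} M.~Denker, F.~Przytycki, M.~Urba\'nski, On the transfer operator for
rational functions on the Riemann sphere, \emph{Ergodic Theory Dynam. Systems} 16 (1996).
\bibitem{Du} R.~Dujardin, Geometric methods in holomorphic dynamics,
\emph{Proceedings of the ICM 2022}; arXiv:2109.04185.
\bibitem{GS} J.~Graczyk, S.~Smirnov, Non-uniform hyperbolicity in complex dynamics,
\emph{Invent. Math.} 175 (2009); arXiv:0810.2309.
\bibitem{Ji1} Z.~Ji, Non-wandering Fatou components for strongly attracting polynomial
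skew products, \emph{J. Geom. Anal.} 30 (2020); arXiv:1802.05972.
\bibitem{Ji2} Z.~Ji, Non-uniform hyperbolicity in polynomial skew products,
\emph{Int. Math. Res. Not.} (2023).
\bibitem{JS} Z.~Ji, W.~Shen, The wandering domain problem for attracting polynomial skew
products, arXiv:2209.01715.
\bibitem{LPS} G.~Levin, F.~Przytycki, W.~Shen, The Lyapunov exponent of holomorphic maps,
\emph{Invent. Math.} 205 (2016); arXiv:1304.6178.
\bibitem{Li} K.~Lilov, \emph{Fatou theory in two dimensions}, PhD thesis, University of
Michigan, 2004.
\bibitem{Mi} J.~Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton
University Press, 2006.
\bibitem{PS} H.~Peters, I.~M.~Smit, Fatou components of attracting skew-products,
\emph{J. Geom. Anal.} 28 (2018); arXiv:1508.06605.
\bibitem{PV} H.~Peters, L.~R.~Vivas, Polynomial skew-products with wandering Fatou-disks,
\emph{Math. Z.} 283 (2016); arXiv:1405.1340.
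\bibitem{P93} F.~Przytycki, Lyapunov characteristic exponents are nonnegative,
\emph{Proc. Amer. Math. Soc.} 119 (1993).
\bibitem{P98} F.~Przytycki, Iterations of holomorphic Collet--Eckmann maps: conformal and
invariant measures, \emph{Trans. Amer. Math. Soc.} 350 (1998).
\bibitem{Su} D.~Sullivan, Quasiconformal homeomorphisms and dynamics I,
\emph{Ann. of Math.} 122 (1985).
\end{thebibliography}

\end{document}
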